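\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bP}{\mathbf P}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Remark}{\medskip\noindent{\bf Remark.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{Tangential Markov Inequalities on\\ Differentially Algebraic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be analytic on $[a,b]$ and satisfy an algebraic differential
equation of any order, linear or not. We prove that
\[ \max_{x\in[a,b]}\left|\frac{d}{dx}P(x,f(x))\right|\le
C(\deg P)^4\max_{x\in[a,b]}|P(x,f(x))| \]
for every polynomial $P$, with $C$ independent of $P$. Whenever $f$ is
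transcendental there are subintervals on which four is the least possible
exponent. We also prove that graphs of such functions in any dimension
admit a tangential Markov inequality of an explicit finite exponent.
\end{abstract}

\section{Introduction}

Inequalities of Markov and Bernstein type for polynomials restricted to a
submanifold have been studied by many authors
[BLMT, FN, RY, BBL, BBLT, CP, Br]. The basic notion is the following.

\medskip\noindent{\bf Definition.} A compact smooth manifold
$\Gamma\subset\R^d$, possibly with boundary, admits a {\it tangential Markov
inequality of exponent} $\ell$ if, for some constant $C$,
\[ |D_TP|\le C(\deg P)^\ell\,\|P\|_\Gamma \]
for every polynomial $P$ and every unit tangent vector $T$ of $\Gamma$.
Throughout, $\|\cdot\|_K$ is the supremum norm on $K$.

\medskip
Among manifolds without boundary, exponent one singles out the algebraic
ones, while some analytic arcs admit no exponent at all [BLMT].
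Transcendental curves with a finite exponent were found by Bos, Brudnyi and
Levenberg.

\begin{Theorem} {\rm ([BBL]).} If $t$ is a polynomial, then the arc
$y=e^{t(x)}$, $a\le x\le b$, admits a tangential Markov inequality of
exponent four.
\end{Theorem}

The exponent is sharp [BBLT]. It was conjectured in [BBL] that $y=f(x)$
admits some exponent whenever $f$ solves a monic linear differential
equation with polynomial coefficients. The problem comes down to bounding
the growth, or the number of zeros, of $P(z,f(z))$ on a disk in terms of
$n=\deg P$. It has been approached in two ways.

The first uses the behaviour of $f$ at infinity. Coman and Poletsky [CP]
obtained the optimal bound $O(n^2)$, and hence exponent four, for entire
functions of finite positive order and sufficiently regular growth.
Transcendental solutions of monic equations are of this kind, so their
theorem covers the conjecture as it was literally stated. Brudnyi [Br]
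treated further classes of entire functions and maps. These results do not
apply when $f$ has singularities in the plane.

The second uses the differential equation. Novikov and Yakovenko gave
exponential bounds for linear equations [NY1] and iterated exponential bounds
for general polynomial vector fields [NY2]. Binyamini [Bi] obtained
polynomial bounds for vector fields over $\overline{\mathbb Q}$ with
``constructible orbits'', a class that includes linear equations with
coefficients in $\overline{\mathbb Q}(z)$. Recently Binyamini and Salant
[BS] proved the bound $O((n+h)^M)$ for polynomials of logarithmic height $h$
over a number field and vector fields in $\C^M$ defined over that field,
under a form of Nesterenko's D-property. Both results have arithmetic and
geometric hypotheses, and their exponents grow with the dimension of the
system, hence with the order of the equation.

We show that for plane curves none of these hypotheses is needed, and that
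the order of the equation has no effect on the exponent. An analytic
function $f$ is called {\it differentially algebraic} if
$Q(z,f,f',\dots,f^{(e)})\equiv0$ for some non-zero polynomial $Q$ with
complex coefficients. Examples are all solutions of linear equations over
$\C(z)$, elliptic and modular functions, the Painlev\'e transcendents, and
compositions of these.

\begin{Theorem}\label{plane}
Let $f$ be analytic on $[a,b]$ and differentially algebraic. There is a
constant $C$ such that
\[ \max_{x\in I}\left|\frac{d}{dx}P(x,f(x))\right|\le
\frac{C}{|I|}\,(\deg P)^4\max_{x\in I}|P(x,f(x))| \]
for all intervals $I\subset[a,b]$ and all $P\in\C[x,y]$. If $f$ is
transcendental, there is an interval $I\subset[a,b]$ on which no smaller
exponent is valid.
\end{Theorem}

The interval may contain singular points of the equation. In higher
dimensions a different argument gives a finite exponent, again with no
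further hypothesis.

\begin{Theorem}\label{space}
Let $f=(f_1,\dots,f_d)$, where each $f_j$ is analytic on $[a,b]$ and
differentially algebraic. Let $\kappa$ be the transcendence degree of
$\C(x,f_1,\dots,f_d)$ over $\C$. There is a constant $C$ such that
\[ \max_{x\in I}\left|\frac{d}{dx}P(x,f(x))\right|\le
\frac{C}{|I|}\,(\deg P)^{4\kappa-2}\max_{x\in I}|P(x,f(x))| \]
for all intervals $I\subset[a,b]$ and all $P\in\C[x,y_1,\dots,y_d]$.
\end{Theorem}

\section{Extremal Functions of Plane Curves}

We write $D(z,r)$ for an open disk, $D_r=D(0,r)$, $dA$ for the area element
and $|E|$ for the length or area of a set $E$. The letter $C$ denotes
constants that may change from line to line but never depend on $n$ or $P$.

Let $f$ be holomorphic on a domain $\Omega\subset\C$ and put
\[ V_n=\{P(z,f(z))\,:\,\deg P\le n\},\qquad n\ge1. \]
For a disk $B\Subset\Omega$, a set $K\Subset\Omega$ and a function
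$\phi\ge1$ we consider the Bernstein--Walsh inequality
\begin{equation}\label{BW}
\|F\|_K\le e^{C\phi(n)}\|F\|_B\qquad(F\in V_n,\ n\ge1),
\end{equation}
where $C$ may depend on $B$ and $K$. In the language of [BBL], it says that
the Siciak type extremal function of $B$, with exponent function $\phi$, is
bounded on $K$.

\begin{Theorem}\label{BWplane}
If $f$ is differentially algebraic, then \eqref{BW} holds with
$\phi(n)=n^2$ for all $B$ and $K$.
\end{Theorem}

\noindent{\bf Remark.} By Jensen's formula, a non-zero $F\in V_n$ then has
$O(n^2)$ zeros in any compact subset of $\Omega$. For transcendental $f$
this is the right order, since $\dim V_n=\binom{n+2}{2}$.

\medskip
We shall substitute the algebraic function defined by $P=0$ into the
differential equation. This Liouville type idea is familiar from estimates
for the order of contact at one point (see [Ko]). To use it on a disk we
combine it with the length--area principle for multivalent functions
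(see [H]). We first reduce to a local statement, by an argument that applies
to any families $V_n$ of holomorphic functions.

\begin{Lemma}\label{local}
Let $Z$ be a closed discrete subset of $\Omega$. Suppose that for each
$z_0\in\Omega\setminus Z$ and all sufficiently small $r>0$, inequality
\eqref{BW} holds for $K=D(z_0,r)$ and every disk
$B\subset\{r<|z-z_0|<2r\}$. Then it holds for all $B$ and $K$.
\end{Lemma}

\Proof Fix $B$, and let $O$ be the set of points of $\Omega\setminus Z$
having a neighbourhood $K$ for which \eqref{BW} holds. It is open and
non-empty. Let $z_0\in\Omega\setminus Z$ be a limit point of $O$. Take
$z_1\in O\setminus\{z_0\}$ close to $z_0$, and apply the hypothesis with
$r=\frac23|z_1-z_0|$ and a small disk about $z_1$. This gives $z_0\in O$.
By connectedness, $O=\Omega\setminus Z$. The maximum principle on small
circles takes care of the points of $Z$, and compactness finishes the proof.
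\eop

Choose an equation $Q(z,f,\dots,f^{(s-1)})=0$ of least total degree, where
$f^{(s-1)}$ is the highest derivative that occurs. The partial derivative of
$Q$ in its last variable does not vanish identically along $f$. Let $Z$ be
its set of zeros. Differentiating the equation, we obtain
\[ f^{(s)}=R(z,f,\dots,f^{(s-1)}), \]
where $R$ is rational and its denominator is non-zero along $f$ outside $Z$.

Fix $z_0$, $r$ and $B$ as in Lemma \ref{local}. After an affine change of
$z$, and after multiplying $f$ by a large constant, we may assume that
$z_0=0$ and $r=1$, that $f$ is holomorphic near $\overline D_7$, and that
the denominator of $R(z,w)$ has no zeros on the set
\[ |z|\le7,\qquad |w-(f,\dots,f^{(s-1)})(z)|\le1. \]
Inequality \eqref{BW} is preserved under limits and scalar multiples. We may
therefore assume that $P$ is irreducible of degree $n$, that
\[ P(z,y)=\prod_{k=1}^n\bigl(y-y_k(z)\bigr), \]
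and that $F=P(z,f(z))\not\equiv0$.

Let $Y$ be the compact Riemann surface of $P=0$. A prime means $d/dz$, and a
subscript $k$ denotes the value of a function on the $k$-th sheet of $Y$.
The genus of $Y$ is at most $(n-1)(n-2)/2$ and $dz$ has at most $2n$ poles,
so $dz$ has at most $n^2$ zeros. Thus $\deg\psi'\le2\deg\psi+n^2$ for every
meromorphic $\psi$ on $Y$, where $\deg$ counts poles with multiplicity.
Consequently the functions
\[ \sigma=y^{(s)},\qquad \rho=y^{(s)}-R(z,y,\dots,y^{(s-1)}) \]
have degree at most $Cn^2$. (If the denominator of $R$ vanishes identically
on $Y$, put $\rho=0$. Then \eqref{ode} below is vacuous.)

On the part of $Y$ over $D_7$ set
\[ g=y-f(z),\qquad J=(g,g',\dots,g^{(s)}). \]
The difference
$g^{(s)}-\rho=R(z,y,\dots,y^{(s-1)})-R(z,f,\dots,f^{(s-1)})$ and its
derivative are $O(|J|)$ where $|J|\le1$. Hence
\begin{equation}\label{ode}
|\rho|\le C|J|\quad\hbox{and}\quad|J'|\le C|J|+|\rho'|
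\qquad\hbox{where }|J|\le1.
\end{equation}
This is all that we shall use of the differential equation. Our first
estimate says that, on average, $J$ is not much larger than $g$.

\begin{Lemma}\label{logder}
We have
\[ \int_{D_2}\sum_{k=1}^n\log\frac{|J_k|}{|g_k|}\,dA\le Cn\log(2n). \]
\end{Lemma}

\Proof Let $\Sigma\subset\C$ consist of the finite critical values of $z$ on
$Y$, and of the finite $z$-coordinates of the zeros and poles of those of
$\rho,\sigma$ that are non-constant. It has at most $Cn^2$ points. Put
$d(z)=\min(1,{\rm dist}(z,\Sigma))$.

Suppose that $\psi$ is holomorphic and zero-free on $D(z,t)$ and takes no
value more than $m$ times. The range of $\log\psi$ then contains no disk of
radius greater than $\pi m$, so Bloch's theorem gives
$|\psi'(z)|\le Cm|\psi(z)|/t$. Therefore
\[ |\rho'|\le Cn^2|\rho|/d,\qquad |\sigma'|\le Cn^2|\sigma|/d. \]
Where $|J|>1$ we have $|\sigma|\le C|J|$ and $|J'|\le C|J|+|\sigma'|$.
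Together with \eqref{ode}, this shows that $|J'|\le Cn^2|J|/d$ everywhere
over $D_7\setminus\Sigma$.

Let $\delta(z)=c\,d(z)/n^2$ with a small constant $c>0$. Take
$\zeta\in D_2\setminus\Sigma$ and write $\delta=\delta(\zeta)$. On
$D(\zeta,3\delta)$ the function $d$ and, by Gronwall's inequality, each
$|J_k|$ stay within a factor $2$ of their values at $\zeta$. In particular
$J_k(\zeta)\ne0$, since $F\not\equiv0$. By Cauchy's estimates there is a
point $\zeta'$ with $|\zeta'-\zeta|\le\delta$ and
$|J_k(\zeta)|\le C\delta^{-s}|g_k(\zeta')|$. The function
$\log(2|J_k(\zeta)|/|g_k|)$ is non-negative and superharmonic on
$D(\zeta',2\delta)\supset D(\zeta,\delta)$. So
\[ \int_{D(\zeta,\delta)}\log\frac{|J_k|}{|g_k|}\,dA
\le C\delta^2\log\frac1\delta
\le C\int_{D(\zeta,\delta/5)}\log\frac1{\delta(z)}\,dA. \]
By Vitali's lemma we can cover $D_2\setminus\Sigma$ by such disks
$D(\zeta,\delta)$ with the disks $D(\zeta,\delta/5)$ disjoint. The integral
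in the statement is thus at most $Cn\int_{D_3}\log(1/\delta(z))\,dA$. Since
$|\{d<t\}|\le Cn^2t^2$ for $t\le1$, this is at most $Cn\log(2n)$. \eop

For $0<\lambda\le1$ we measure the proximity of $Y$ to the graph of $f$ by
\[ m_\lambda(z)=\sum_{k=1}^n\log^+\frac{\lambda}{|g_k(z)|}. \]
No constant below depends on $\lambda$. We next show that if $m_\lambda$ is
large on average, then $Y$ follows the graph all the way around most
circles.

\begin{Lemma}\label{follow}
For every $\eta>0$ there is a constant $L$ with the following property. If
$\int_{D_2}m_\lambda\,dA\ge Ln^2$, then for all $r\in(1,2)$ outside a set of
measure at most $\eta$,
\[ \min_k|g_k(z)|<\lambda\qquad\hbox{whenever }|z|=r. \]
\end{Lemma}

\Proof Let $\chi(t)=t-1-\log t$ for $0\le t\le1$ and $\chi(t)=0$ for
$t\ge1$, and put
\[ W(z)=\sum_{k=1}^n\chi\bigl(|J_k(z)|^2/\lambda^2\bigr). \]
This is a continuous map of $D_7$ into $[0,\infty]$. The function $\chi$ is
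$C^{1,1}$ near $1$, and $\log|J|$ is subharmonic away from the poles of $J$.
So the distributional Laplacian of $\chi(|J|^2/\lambda^2)$ on $Y$ is at most
the restriction of $\lambda^{-2}\Delta|J|^2$ to $\{|J|<\lambda\}$. Summing
over the sheets gives $\Delta W\le\mu$ on $D_7$, where
\[ \mu=\frac4{\lambda^2}\sum_k{\bf 1}_{\{|J_k|<\lambda\}}|J_k'|^2\,dA. \]
By \eqref{ode} and the area formula,
\[ \mu(D_7)\le Cn+\frac8{\lambda^2}\sum_k
\int_{\{|\rho_k|\le C\lambda\}}|\rho_k'|^2\,dA
\le Cn+C\deg\rho\le Cn^2. \]

Let $p(z)=\frac1{2\pi}\int_{D_7}\log(14/|z-\zeta|)\,d\mu(\zeta)$. Then $W+p$
is non-negative and superharmonic on $D_7$. Since
$\chi(t)\ge\log^+(1/t)-1$, Lemma \ref{logder} gives
$\int_{D_2}W\,dA\ge(2L-C)n^2$. For $z\in D_2$ we average over
$D(z,4)\supset D_2$ and find
\[ W(z)+p(z)\ge\frac{(2L-C)n^2}{16\pi}. \]
On the other hand,
\[ \int_1^2\sup_{|z|=r}p(z)\,dr\le\frac1{2\pi}\int_{D_7}\int_1^2
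\log\frac{14}{\bigl|r-|\zeta|\bigr|}\,dr\,d\mu(\zeta)\le Cn^2. \]
Hence $p\le Cn^2/\eta$ on $|z|=r$ for all $r$ outside a set of measure at
most $\eta$. If $L$ is large, then $W>0$ on these circles. At each of their
points some $|g_k|\le|J_k|$ is therefore less than $\lambda$. \eop

The sheet that follows the graph may change many times along a circle. The
next lemma shows that the total cost of these changes depends only on the
number of sheets.

\begin{Lemma}\label{hop}
Let $h,u_0,\dots,u_n$ be real functions on $[0,l]$, with $h$ continuous and
the $u_k$ Lipschitz. Let $v$ be integrable and $\varepsilon>0$. Suppose that
$u_k'\le v$ almost everywhere for each $k$, and that
$\min_k|h-u_k|\le\varepsilon$ everywhere. Then
\[ h(t)\le h(0)+\int_0^tv+3(n+1)\varepsilon,\qquad 0\le t\le l. \]
\end{Lemma}

\Proof Subtracting $\int_0^tv$ from all the functions, we may assume that
$v=0$, so that the $u_k$ are non-increasing. If the conclusion fails, there
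are times $t_0<\dots<t_{n+1}$ with $h(t_i)=h(0)+3i\varepsilon$. At two of
them, say $t_i<t_j$, the same $u_k$ is within $\varepsilon$ of $h$. Then
$u_k(t_j)-u_k(t_i)\ge\varepsilon$, a contradiction. \eop

\noindent{\bf Proof of Theorem \ref{BWplane}.} Take $\eta=|B|/(16\pi)$ and
let $L$ be given by Lemma \ref{follow}. The integral
$\int_{D_2}m_\lambda\,dA$ is continuous in $\lambda$ and tends to $0$ with
$\lambda$. Let $\lambda\in(0,1]$ be the largest number for which it is at
most $Ln^2$. Define
\[ H(z,y)=\sum_{k=1}^n\log\max(\lambda,|y-y_k(z)|),\qquad
h(z)=H(z,f(z)). \]
Then $h$ is continuous, and $h=\log|F|+m_\lambda$ away from the zeros of
$F$. Put $\beta=\log\|F\|_B+2Ln^2/|B|$ and $y_0(z)=0$. We claim that there
is a set $E\subset(1,2)$ with $|E|\ge\eta$ such that, for $r\in E$,
\begin{itemize}
\item[(i)] $h\le\beta$ at some point of the circle $|z|=r$;
\item[(ii)] $\min_{0\le k\le n}|f-y_k|\le C\lambda$ at every point of that
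circle.
\end{itemize}
Indeed, $h\le\beta$ on a subset of $B$ of area at least $|B|/2$, so (i)
holds for a set of radii of measure at least $|B|/(8\pi)=2\eta$. If
$\lambda=1$, then (ii) always holds, with $k=0$. If $\lambda<1$, then
$\int_{D_2}m_\lambda\,dA=Ln^2$ and Lemma \ref{follow} applies. This proves
the claim. We may also assume that these circles avoid the critical values
of $z$ on $Y$.

We now compare $H$ with the smooth function
\[ U(z,y)=\frac12\log\sum_{j=0}^n
\left|\frac{\lambda^j}{j!}\,\partial_y^jP(z,y)\right|^2. \]
On the circle $|w|=1$ the function $|P(z,y+\lambda w)|$ has geometric mean
$e^H$, quadratic mean $e^U$, and maximum at most $2^ne^H$. So
$H\le U\le H+n\log2$. Also
$|H(z,y)-H(z,\tilde y)|\le n\log(1+|y-\tilde y|/\lambda)$. Writing
$U_k(z)=U(z,y_k(z))$, we deduce from (ii) that
\begin{equation}\label{near}
\min_{0\le k\le n}|h(z)-U_k(z)|\le Cn\qquad(|z|\in E).
\end{equation}

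The restriction of $U$ to $Y$ is the logarithm of the norm of a meromorphic
vector whose last component is the constant $\lambda^n$. It is therefore
smooth and subharmonic, except for logarithmic poles over $z=\infty$. There
$y=O(|z|)$ and $U\le n\log|z|+O(1)$, so the poles have total order at most
$n^2$. By Green's formula, the flux of $U$ through any regular level curve
is at most $2\pi n^2$. On the line $y=0$ the corresponding bound is
$2\pi n$. For $T>0$ put
\[ v(z)=\max_{0\le k\le n}{\bf 1}_{\{\beta<U_k<\beta+T\}}|\nabla U_k(z)|. \]
The coarea formula gives
\[ \int_{\C}v^2\,dA\le\sum_{k=0}^n\int_{\{\beta<U_k<\beta+T\}}
|\nabla U_k|^2\,dA\le2\pi(n^2+n)T. \]
By the Cauchy--Schwarz inequality there is an $r\in E$ with
$\int_{|z|=r}v\,|dz|\le Cn\sqrt T$.

Go once around this circle at unit speed, starting from the point given by
(i) and continuing the $y_k$ analytically. Let
$\tau(t)=\min(\max(t,\beta),\beta+T)$. By \eqref{near}, Lemma \ref{hop}
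applies to $\tau(h)$ and the $\tau(U_k)$, with $\varepsilon=Cn$. Hence
\[ \tau(h)\le\beta+Cn\sqrt T+Cn^2\qquad\hbox{on }|z|=r, \]
with $C$ independent of $T$. If $T$ is a sufficiently large constant
multiple of $n^2$, the right side is less than $\beta+T$. Then
$\log|F|\le h<\beta+T$ on the circle, and the maximum principle gives
$\|F\|_{D_1}\le e^{Cn^2}\|F\|_B$. Lemma \ref{local} completes the proof.
\eop

The passage from \eqref{BW} to a Markov inequality is due to
[BBL, Theorems 2.6 and 2.9]. We include a proof because we want uniformity
in the interval. It is valid for arbitrary families $V_n$.

\begin{Proposition}\label{markov}
Suppose that $[a,b]\subset\Omega$ and that \eqref{BW} holds for all $B$ and
$K$. Then $\|F'\|_I\le C\phi(n)^2|I|^{-1}\|F\|_I$ for all $F\in V_n$ and all
intervals $I\subset[a,b]$.
\end{Proposition}

\Proof Choose $r_0$ so that $\Omega$ contains the $5r_0$-neighbourhood of
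$[a,b]$. It suffices to treat $I=[x_0-r,x_0+r]$ with $r\le r_0$. Each disk
$D(x_0,2r_0)$ contains one of finitely many fixed disks, so
\[ \|F\|_{D(x_0,4r_0)}\le e^{C\phi(n)}\|F\|_{D(x_0,2r_0)}. \]
By Hadamard's three circles theorem the same holds with $r$ in place of
$r_0$. Rescale so that $I=[-1,1]$. The two constants theorem in
$D_4\setminus I$ gives
$\|F\|_{D_2}\le\|F\|_I^\theta\|F\|_{D_4}^{1-\theta}$ with an absolute
$\theta\in(0,1)$. Therefore
\begin{equation}\label{segment}
\|F\|_{D_4}\le e^{C\phi(n)}\|F\|_I.
\end{equation}
Let $G(z)=\log|z+\sqrt{z^2-1}|$ be the Green function of $\C\setminus I$. By
\eqref{segment} and the maximum principle,
$|F|\le e^{C\phi(n)G}\|F\|_I$ where $G\le1$. Since
$G(z)^2\le2\,{\rm dist}(z,I)$, we have $|F|\le C\|F\|_I$ within distance
$1/(2\phi(n)^2)$ of $I$. Now apply Cauchy's estimate. \eop

It remains to show that the exponent cannot be lowered. Let $M_n(t)$ be the
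maximum of $\|F'\|_{[a,a+t]}/\|F\|_{[a,a+t]}$ over non-zero $F\in V_n$.

\begin{Proposition}\label{sharp}
Let $f$ be analytic on $[a,b]$, differentially algebraic and transcendental.
Then $\limsup_{n\to\infty}M_n(t)/n^4>0$ for a set of $t\in(0,b-a)$ of
positive measure.
\end{Proposition}

\Proof Let $F_1,\dots,F_N$ be a basis of $V_n$, so that $N=\binom{n+2}2$,
and put
\[ {\cal D}(z_1,\dots,z_N)=\det[F_i(z_j)],\qquad
\Lambda(t)=\log\max_{[a,a+t]^N}|{\cal D}|. \]
The function $\Lambda$ is locally Lipschitz. Suppose that it is
differentiable at $t$. Let $x_1,\dots,x_N$ be (necessarily distinct) points
at which the maximum is attained, and let $\ell_j\in V_n$ be the associated
Lagrange functions. By extremality, $\|\ell_j\|_{[a,a+t]}=\ell_j(x_j)=1$.
Dilating the points about $a$ gives
\[ \Lambda'(t)=\sum_j\frac{x_j-a}{t}\,{\rm Re}\,\ell_j'(x_j). \]
Interior points and the point $a$ contribute nothing, so
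\begin{equation}\label{fekete}
\Lambda'(t)\le M_n(t).
\end{equation}

Fix a small $t_1>0$. Using \eqref{segment} in each variable, we get
$\log|{\cal D}|\le\Lambda(t_1)+CNn^2$ on $D(a,t_1)^N$. Being alternating,
${\cal D}$ vanishes to order at least $\binom N2$ at $(a,\dots,a)$. By the
Schwarz lemma,
\[ \Lambda(t_1)-\Lambda(t_0)\ge\binom N2\log\frac{t_1}{t_0}-CNn^2,
\qquad 0<t_0<t_1. \]
Since $N-1\ge n^2/2$, we can fix $t_0$, independently of $n$, so that the
right side is at least $n^4$. Thus $\int_{t_0}^{t_1}M_n(t)n^{-4}\,dt\ge1$.
The integrands are uniformly bounded by Proposition \ref{markov}, and
Fatou's lemma gives the result. \eop

Theorem \ref{plane} now follows from Theorem \ref{BWplane} and Propositions
\ref{markov} and \ref{sharp}.

\section{Extremal Functions of Space Curves}

In higher dimensions $P=0$ is no longer a curve, and we rely instead on a
B\'ezout estimate for the leaves of a real polynomial foliation. For
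Pfaffian systems such estimates are due to Khovanskii [Kh], who also raised
the question for general systems; see [BN] for local results. We lower the
dimension one step at a time, as he does. In place of Rolle's theorem we use
a variant of the computation behind the monotonicity formula for
submanifolds [A].

\begin{Theorem}\label{bezout}
Let $\xi_1,\dots,\xi_p$ be polynomial vector fields on $\R^M$, $1\le p<M$,
and let ${\cal B}$ be an open ball. Let $q$ be a smooth submersion of a
neighbourhood of $\overline{\cal B}$ into $\R^{M-p}$ such that the $\xi_i$
form a basis of $\ker dq$ at each point. Fix $L\ge1$ and $1\le\nu\le M$.
Then there is a constant $C$ with the following property. Suppose that the
real polynomials $P_1,\dots,P_p$ have degree at most $Ln$ in each of the
first $\nu$ variables and at most $L$ in each of the others. Then, for every
$c\in\R^{M-p}$,
\[ \#\{x\in{\cal B}\,:\,q=c,\ P_1=\dots=P_p=0,\ \det[\xi_iP_j]\ne0\}
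\le Cn^\nu. \]
\end{Theorem}

\Proof Call a polynomial $L$-{\it admissible} if it satisfies these degree
bounds. A bounded number of sums, products and partial derivatives of
$L$-admissible polynomials gives an $L'$-admissible one, with $L'$
independent of $n$. We call the result simply admissible.

Let $\bP$ be a tuple of $M-k$ polynomials, $0\le k\le M-p$, with Jacobian
matrix $G$. Let $\Xi$ be the matrix with columns $\xi_i$, and put
\[ Y(\bP)=\{x\in{\cal B}\,:\,\bP=0,\ {\rm rank}\,G=M-k,\
{\rm rank}\,G\Xi=p\}. \]
This is a $k$-dimensional manifold whose tangent spaces meet $\ker dq$
trivially. For $\delta>0$ it is therefore immersed in
$\R^{M-p+1}\setminus\{0\}$ by
\[ u=(q-c,\delta). \]
{\it All lengths, gradients and volumes on $Y=Y(\bP)$ refer to the metric
induced by $u$.} Split the position vector into its tangential and normal
parts, $u=u^\top+u^\perp$, and note that $|u^\perp|\ge\delta$. Define
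\[ \Theta(Y)=\int_Y\frac{|u^\perp|}{|u|^{k+1}}. \]
This is the volume, with multiplicity, of the radial projection of $u(Y)$ to
the unit sphere. We prove by induction on $k$ that, for every $L$,
\begin{equation}\label{theta}
\Theta(Y(\bP))\le Cn^\nu
\end{equation}
for all $L$-admissible $\bP$, with $C$ independent of $\bP$, $n$, $c$ and
$\delta$.

If $k=0$, then $\Theta(Y)$ is the number of points of $Y$. This is at most
$M!\,L^Mn^\nu$, by B\'ezout's theorem for a product of projective lines.

Let $k\ge1$. For a hypersurface $S\subset Y$ with unit normal $e$ in $Y$,
the definition gives
\begin{equation}\label{slice}
\Theta(S)=\int_S\frac{\sqrt{|u^\perp|^2+(u\cdot e)^2}}{|u|^k}.
\end{equation}

We first bound the second fundamental form $\II$ of the immersion. With
${\cal N}=G^t(GG^t)^{-1}G$, the Euclidean orthogonal projection of $\R^M$
onto $T_xY\oplus\ker dq_x$ is
\[ \Phi={\rm Id}-{\cal N}
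+{\cal N}\Xi(\Xi^t{\cal N}\Xi)^{-1}\Xi^t{\cal N}. \]
Let $\psi_1,\psi_2,\dots$ list the coordinates of $x$ and the entries of
$\Phi$. They take values in a fixed bounded interval, and $\psi_i=A_i/B_i$
with $A_i,B_i$ admissible and $B_i\ne0$ on $Y$.

Consider the manifold of all pairs $(x,\Phi)$ in which $x$ is near
$\overline{\cal B}$ and $\Phi$ is an orthogonal projection of rank $k+p$
whose range contains $\ker dq_x$. On this manifold the space
$du_x({\rm range}\,\Phi)$ has constant dimension $k$. So the orthogonal
projection $\Pi$ onto it is a smooth function of $(x,\Phi)$, and this
function does not depend on $\bP$, $c$ or $\delta$. Its differential is
bounded on the compact set of pairs with $x\in\overline{\cal B}$. Along $Y$
it is the projection onto $du(T_xY)$, and $\II(v,w)=(d\Pi(v))w$. Hence
\begin{equation}\label{curv}
|\II(v,w)|\le C|w|\sum_i|\nabla\psi_i\cdot v|.
\end{equation}
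The set $\{x\in Y:\psi_i=t,\ \nabla\psi_i\ne0\}$ is an open subset of
$Y(\bP,A_i-tB_i)$. By the coarea formula, \eqref{slice} and the induction
hypothesis,
\begin{equation}\label{coarea}
\int_Y\frac{|u^\perp|\,|\nabla\psi_i|+|\nabla\psi_i\cdot u^\top|}{|u|^k}
\le Cn^\nu.
\end{equation}

Now let $\theta=|u^\perp|/|u|\in(0,1]$, and consider the tangent vector
field
\[ X=(2-\theta)\,\frac{u^\top}{|u|^k}. \]
Write $\omega=u^\perp/|u^\perp|$. We have the standard identities
\[ \nabla|u|=\frac{u^\top}{|u|},\qquad
{\rm div}\,u^\top=k+u^\perp\cdot{\rm tr}\,\II,\qquad
\nabla|u^\perp|\cdot v=-\omega\cdot\II(v,u^\top). \]
They give
\[ |u|^k\,{\rm div}\,X=(2-\theta)(k\theta^2+u^\perp\cdot{\rm tr}\,\II)
+\theta(1-\theta^2)+\frac{\omega\cdot\II(u^\top,u^\top)}{|u|}. \]
Since $(2-\theta)k\theta^2\ge\theta^3$, it follows from \eqref{curv} that
\begin{equation}\label{div}
\frac{|u^\perp|}{|u|^{k+1}}\le{\rm div}\,X+C\sum_i
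\frac{|u^\perp|\,|\nabla\psi_i|+|\nabla\psi_i\cdot u^\top|}{|u|^k}.
\end{equation}

To integrate this, write ${\cal B}=\{|x-x_0|<r\}$ and introduce the
admissible polynomial
\[ Q=(r^2-|x-x_0|^2)\det(GG^t)\det\bigl((G\Xi)^tG\Xi\bigr). \]
The sets $Y_\varepsilon=Y\cap\{Q\ge\varepsilon\}$, $\varepsilon>0$, are
compact and exhaust $Y$. If $\varepsilon$ is a regular value of $Q|_Y$, then
$Y_\varepsilon$ is a manifold with boundary, and
$\partial Y_\varepsilon\subset Y(\bP,Q-\varepsilon)$. By the divergence
theorem, \eqref{slice} and the induction hypothesis,
\[ \int_{Y_\varepsilon}{\rm div}\,X\le2\,\Theta(\partial Y_\varepsilon)
\le Cn^\nu. \]
Integrate \eqref{div} over $Y_\varepsilon$, use \eqref{coarea}, and let
$\varepsilon\to0$ through regular values. This proves \eqref{theta}.

Finally take $k=M-p$ and $\bP=(P_1,\dots,P_p)$. Any $m$ of the points to be
counted have disjoint neighbourhoods in $Y(\bP)$ that $q-c$ maps
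diffeomorphically onto a ball $\{|w|<t\}$ in $\R^k$. Here
$|u^\perp|=\delta$, so
\[ Cn^\nu\ge m\int_{|w|<t}\frac{\delta\,dw}{(|w|^2+\delta^2)^{(k+1)/2}}. \]
As $\delta\to0$ the integral tends to a positive constant depending only on
$k$. \eop

\noindent{\bf Remark.} In particular, a polynomial of degree $n$ has
$O(n^M)$ simple zeros on a compact non-singular piece of a real trajectory
of any polynomial vector field in $\R^M$.

\medskip
We return to \eqref{BW}. Now $f=(f_1,\dots,f_d)$ is holomorphic on $\Omega$,
and $V_n=\{P(z,f(z)):\deg P\le n\}$ as before.

\begin{Theorem}\label{BWspace}
Suppose that each $f_j$ is differentially algebraic and that
$\C(z,f_1,\dots,f_d)$ has transcendence degree $\kappa$. Then \eqref{BW}
holds with $\phi(n)=n^{2\kappa-1}$ for all $B$ and $K$.
\end{Theorem}

\Proof We may assume that $z,f_1,\dots,f_{\kappa-1}$ is a transcendence
basis. Then there are relations
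\[ \alpha f_j^{e_j}=\sum_{i<e_j}a_{ij}f_j^i\qquad(\kappa\le j\le d), \]
with $\alpha,a_{ij}\in\C[z,f_1,\dots,f_{\kappa-1}]$ and $\alpha\ne0$. Let
$F\in V_n$ be non-zero. At most $n$ rounds of reduction by these relations
give
\[ \tilde F:=\alpha^nF=\tilde P(z,f), \]
where $\tilde P$ has degree at most $Cn$ in its first $\kappa$ variables and
at most $C$ in the others.

As in Section 2, the vector $w(z)$ formed by the $f_j$ and suitably many of
their derivatives satisfies a system $w'=R(z,w)/S(z,w)$. Here $R$ is a
polynomial map, $S$ is a polynomial, and $S(z,w(z))\not\equiv0$. Let $Z$ be
the set of zeros of $\alpha S$ along this solution, and fix
$z_0\in\Omega\setminus Z$.

Regard $(z,w)$-space as a real vector space. The real polynomial vector
fields $\xi=(|S|^2,\overline SR)$ and $i\xi$ do not vanish at
$(z_0,w(z_0))$. By the flow box theorem, each satisfies the hypotheses of
Theorem \ref{bezout}, with $p=1$, in a small ball ${\cal B}$ about this
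point. Let ${\cal Q}$ be the closed square with centre $z_0$ and sides of
length $6r$ parallel to the axes. We take $r$ so small that
${\cal Q}\subset\Omega\setminus Z$ and the graph of $w$ over ${\cal Q}$ lies
in ${\cal B}$.

Consider a horizontal segment ${\rm Im}\,z=y_0$ of ${\cal Q}$ that contains
no zero of $\tilde F$. The graph of $w$ over it is a piece of a trajectory
of $\xi$, so it lies in a level set of $q$. For real $\vartheta$, the real
polynomial
\[ {\rm Im}\bigl(e^{-i\vartheta}\tilde P(x+iy_0,w)\bigr) \]
has degree at most $Cn$ in $x$ and in the real and imaginary parts of the
coordinates corresponding to $f_1,\dots,f_{\kappa-1}$. Its degree in all
other variables is bounded. By Theorem \ref{bezout} with $\nu=2\kappa-1$,
the function ${\rm Im}(e^{-i\vartheta}\tilde F)$ has at most $C\phi(n)$
simple zeros on the segment. Integrating over $\vartheta\in[0,\pi)$, we see
that the total variation of $\arg\tilde F$ on the segment is at most
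$C\phi(n)$. The field $i\xi$ gives the same bound on vertical segments.

By Fubini's theorem and the Cauchy--Riemann equations,
\[ \int_{\cal Q}\bigl|\nabla\log|\tilde F|\bigr|\,dA\le C\phi(n). \]
Now $\log|\tilde F|\in W^{1,1}({\cal Q})$, and $\log|\alpha^n|=O(n)$ on
${\cal Q}$. Poincar\'e's inequality therefore provides a number $\beta$ with
\[ \int_{\cal Q}\bigl|\log|F|-\beta\bigr|\,dA\le C\phi(n). \]
By the sub-mean value inequality, $\log|F|\le\beta+C\phi(n)$ on $D(z_0,r)$.
Averaging over a disk $B\subset{\cal Q}$ gives
$\log\|F\|_B\ge\beta-C\phi(n)/|B|$. Thus Lemma \ref{local} applies. \eop

Theorem \ref{space} follows from Theorem \ref{BWspace} and Proposition
\ref{markov}.

\section{Concluding Remarks}

By Jensen's formula, Theorem \ref{BWspace} bounds the number of zeros of a
non-zero $P(z,f(z))$ in a compact set by $C(\deg P)^{2\kappa-1}$. The
coordinates of a trajectory of a polynomial vector field are differentially
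algebraic functions of time. So this is a polynomial zero estimate for every
such trajectory, with arbitrary complex coefficients in both the field and
the polynomial.

For $d\ge2$ we have not determined the best exponent in Theorem \ref{space}.
It is at least $2\kappa$. Indeed, \eqref{fekete} holds in any dimension,
with $N=\dim V_n\ge\binom{n+\kappa}{\kappa}$, and
$\Lambda(t)\le\binom N2\log t+O(1)$ as $t\to0$ for fixed $n$. Hence
$\sup_t\,tM_n(t)\ge\binom N2$. We conjecture that \eqref{BW} always holds
with $\phi(n)=n^\kappa$, so that $2\kappa$ is the true exponent. The results
above confirm this for $d=1$.

\bigskip
\centerline{\bf REFERENCES}
\begin{description}

\item{[A]} Allard, W.K., {\it On the first variation of a varifold},
{\bf Ann. of Math.}, 95 (1972), 417--491.

\item{[Bi]} Binyamini, G., {\it Zero counting and invariant sets of
differential equations}, arXiv:1510.00120.

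\item{[BN]} Binyamini, G. and Novikov, D., {\it Multiplicities of Noetherian
deformations}, arXiv:1406.5959.

\item{[BS]} Binyamini, G. and Salant, Y., {\it Sharp zero estimates for
trajectories of polynomial vector fields}, arXiv:2609.24148.

\item{[BBL]} Bos, L., Brudnyi, A. and Levenberg, N., {\it A tangential
Markov inequality on exponential curves}, arXiv:math/0104238.

\item{[BBLT]} Bos, L., Brudnyi, A., Levenberg, N. and Totik, V.,
{\it Tangential Markov inequalities on transcendental curves},
{\bf Constr. Approx.}, 19 (2003), 339--354.

\item{[BLMT]} Bos, L., Levenberg, N., Milman, P. and Taylor, B.A.,
{\it Tangential Markov inequalities characterize algebraic submanifolds of
$\R^N$}, {\bf Indiana Univ. Math. J.}, 44 (1995), 115--138.

\item{[Br]} Brudnyi, A., {\it Bernstein type inequalities for restrictions
of polynomials to complex submanifolds of $\C^N$}, arXiv:1612.08736.

\item{[CP]} Coman, D. and Poletsky, E.A., {\it Transcendence measures and
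algebraic growth of entire functions}, {\bf Invent. Math.}, 170 (2007),
103--145.

\item{[FN]} Fefferman, C. and Narasimhan, R., {\it A local Bernstein
inequality on real algebraic varieties}, {\bf Math. Z.}, 223 (1996),
673--692.

\item{[H]} Hayman, W.K., {\bf Multivalent Functions}, 2nd ed., Cambridge
U. Press, 1994.

\item{[Kh]} Khovanskii, A.G., {\bf Fewnomials}, Translations of Math.
Monographs, Vol. 88, AMS, 1991.

\item{[Ko]} Kolchin, E.R., {\it Rational approximation to solutions of
algebraic differential equations}, {\bf Proc. Amer. Math. Soc.}, 10 (1959),
238--244.

\item{[NY1]} Novikov, D. and Yakovenko, S., {\it A complex analogue of the
Rolle theorem and polynomial envelopes of irreducible differential equations
in the complex domain}, {\bf J. London Math. Soc.}, 56 (1997), 305--319.

\item{[NY2]} Novikov, D. and Yakovenko, S., {\it Trajectories of polynomial
vector fields and ascending chains of polynomial ideals},
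{\bf Ann. Inst. Fourier}, 49 (1999), 563--609.

\item{[RY]} Roytvarf, N. and Yomdin, Y., {\it Bernstein classes},
{\bf Ann. Inst. Fourier}, 47 (1997), 825--858.

\end{description}

\end{document}
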